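# Honest confidence intervals for precision matrix entries beyond square-root sparsity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study inference for one entry of a $p\times p$ precision matrix with $s$-sparse columns, based on $n$ observations. De-sparsified estimators have a remainder of order $s\log p/n$ and therefore require $s=o(\sqrt n/\log p)$. We show that this remainder is not optimal in general. For $p=O(n)$ and sub-Gaussian data, we obtain uniform asymptotic normality at rate $\sqrt n$ when $s=o(n^{2/3}/\log n)$, and we prove that the exponent $2/3$ cannot be increased. For Gaussian data and $p\ge n$, we attain the rate
$$\min\Big\{\frac1{\sqrt n}+\frac{s\log p}{n},\ \ \frac{\sqrt p}{n}\Big(1+\frac{(s\log p)^{3/2}}{n}\Big)\Big\}.$$
Only the two columns of interest need to be sparse. In that model, we show that this rate has the minimax exponent for all $p=n^a$ and $s=n^b$ with $0<b<1<a$.

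## 1 Introduction

Let the rows $X_1,\dots,X_n$ of an $n\times p$ matrix $\mathbf X$ be i.i.d. with mean zero, covariance $\Sigma$ and precision matrix $\Theta=\Sigma^{-1}$. In a Gaussian graphical model, $\Theta_{ij}$ measures the dependence between variables $i$ and $j$ given all the others. A confidence interval for $\Theta_{ij}$ is *honest* if its coverage holds uniformly over the model. We ask how short honest intervals can be, and how much sparsity is needed for length $n^{-1/2}$.

### 1.1 Overview of related work

Janková and van de Geer (2017) de-sparsify the nodewise Lasso, building on Zhang and Zhang (2014) and van de Geer et al. (2014). Their main theorem gives uniform asymptotic normality for sub-Gaussian data with bounded spectrum, provided $s=o(\sqrt n/\log p)$. For larger $s$ their rate is $n^{-1/2}+s\log p/n$. Ren et al. (2015) obtain the same rate for Gaussian data and show that it is minimax if $p\ge s^\nu$ for some $\nu>2$. This leaves open the range $s>\sqrt p$.

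Results for linear regression leave a similar gap. Javanmard and Montanari (2018) go beyond square-root sparsity when the design covariance is known, or when one of two sparsity levels is still $o(\sqrt n/\log p)$. With known design covariance, the noise variance can be estimated at rate $\sqrt p/n$ without sparsity (Dicker, 2014; Verzelen and Gassiat, 2018). This fails when the covariance is unknown (Verzelen and Gassiat, 2018; Kong and Valiant, 2018). Lu (2026) determines the minimax rate for a coefficient when $p/n$ is a constant greater than one and nothing is sparse. That rate is polynomially slower than $n^{-1/2}$.

### 1.2 Contributions and outline

For $p=O(n)$, we relax the sparsity condition of Janková and van de Geer to $s=o(n^{2/3}/\log n)$, under the same distributional assumptions. We also show that the exponent $2/3$ and the restriction $p=O(n)$ are both needed in their model.

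When only columns $i$ and $j$ are assumed sparse, we find the minimax exponent in the whole polynomial range. For $n<p<n^{4/3}$ it has five regimes, of which the first two were known:

| Sparsity | Rate, up to $n^{o(1)}$ |
|---|---|
| $s\le\sqrt n$ | $n^{-1/2}$ |
| $\sqrt n\le s\le\sqrt p$ | $s/n$ |
| $\sqrt p\le s\le n^{2/3}$ | $\sqrt p/n$ |
| $n^{2/3}\le s\le n^2/p$ | $\sqrt p\,s^{3/2}/n^2$ |
| $n^2/p\le s<n$ | $s/n$ |

Section 2 defines the estimator and Section 3 states the results. Section 4 compares the methods with earlier ones, and Section 5 lists what remains open. The proofs are in the Supplementary material.

*Notation.* We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_F$ for the Frobenius norm, and $\Theta_j$ for the $j$-th column of $\Theta$. Put
$$\epsilon=\sqrt{\frac{s\log(p\vee n)}{n}},\qquad \|A\|_{(s)}=\sup\{|x^TAx'|:\ \|x\|=\|x'\|=1,\ \|x\|_0,\|x'\|_0\le 4s\}.$$
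The constants $c,C>0$ may change from line to line and do not depend on $n,p,s$ or $\Theta$.

## 2 A twice de-sparsified estimator

The estimator uses an upper bound $s$ on the sparsity and a number $L>1$ such that the spectrum of $\Theta$ lies in $[1/L,L]$. Split the sample into four parts of size $m=\lfloor n/4\rfloor$. Let $\hat\Sigma_1,\hat\Sigma_2,\hat\Sigma_3$ be the uncentred sample covariances of the first three parts. The initial estimator is
$$\hat\theta_j\in\arg\min\{\tfrac12\theta^T\hat\Sigma_1\theta-e_j^T\theta:\ \|\theta\|_0\le s,\ \|\theta\|\le L\}.$$
Write $\Delta_j=\Theta_j-\hat\theta_j$. Ordinary de-sparsification corrects $\hat\theta_j$ in the direction $\hat\theta_i$ and leaves a bias $-\Delta_i^T\Sigma\Delta_j$. We first correct the direction itself, using a matrix $M$:
$$w_i=\hat\theta_i+M(e_i-\hat\Sigma_2\hat\theta_i),\qquad \hat T_{ij}=e_i^T\hat\theta_j+w_i^T(e_j-\hat\Sigma_3\hat\theta_j).\tag{1}$$
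The bias becomes $\Delta_j^T(\Sigma M\Sigma-\Sigma)\Delta_i$. Since $\Delta_i$ and $\Delta_j$ are sparse, $M$ need not be close to $\Theta$. It suffices that $\|\Sigma M\Sigma-\Sigma\|_{(s)}$ is small, and this can be achieved without any structure on $\Sigma$.

To construct $M$, fix an integer $\ell$ with $(1-L^{-2})^\ell\le1/4$, and put $T=\lceil\log_2n\rceil$. Let $G_0$ minimize $\|G-\hat\Sigma_1\|_{(s)}$ over $\|G\|\le L$. For $t=0,\dots,T-1$, take $2\ell$ fresh batches of size $\lfloor n/(20\ell(t+1)^2)\rfloor$ from the fourth part. Call their sample covariances $S_1,\dots,S_\ell,S_1',\dots,S_\ell'$. Set
$$\hat P=\frac1L\sum_{r=0}^{\ell-1}\prod_{u=1}^{r}(I-S_u/L),$$
and define $\hat P'$ in the same way from the $S_u'$. Then put
$$N_t=\hat PG_t\hat P',\qquad G_{t+1}\in\arg\min_{\|G\|\le L2^{-t-1}}\|G-(G_t-S_\ell N_tS_\ell')\|_{(s)}.$$
Finally, let $M=\sum_{t<T}N_t$.

## 3 Theoretical results

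We use the following conditions, with fixed constants $L>1$, $K_0$ and $\omega>0$.

- **A1** (Bounded spectrum) The eigenvalues of $\Theta$ lie in $[1/L,L]$.
- **A2** (Sparsity) $\epsilon=o(1)$.
- **A3** (Sub-Gaussianity) $\mathbb E\exp((x^TX_1)^2/K_0^2)\le2$ for all $\|x\|\le1$.
- **A4** (Non-degeneracy) $\sigma_{ij}^2:=\operatorname{var}(\Theta_i^TX_1X_1^T\Theta_j)\ge\omega^2$.

Let $\mathcal G(s)$ consist of the matrices satisfying A1 with at most $s$ non-zero entries in every column. This is the class of Ren et al. and of Janková and van de Geer. Let $\mathcal G_{ij}(s)\supset\mathcal G(s)$ be the class in which only columns $i$ and $j$ are restricted. We allow $i=j$. Stochastic order symbols are uniform over the distributions satisfying the stated conditions.

**Lemma 1.** *Assume A1–A3 and $p=O(n)$. With probability tending to one, $\|M\|\le C$ and $\|\Sigma M\Sigma-\Sigma\|_{(s)}\le C\epsilon$.*

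The remainder of (1) is therefore cubic in $\epsilon$.

**Lemma 2.** *Assume A2, A3, $p=O(n)$ and $\Theta\in\mathcal G_{ij}(s)$. Then*
$$\hat T_{ij}-\Theta_{ij}=-w_i^T(\hat\Sigma_3-\Sigma)\hat\theta_j+O_{\mathbb P}(\epsilon^3+\epsilon/\sqrt n).$$

Let $\hat\sigma_{ij}^2$ be the sample variance of $w_i^TX_kX_k^T\hat\theta_j$ over the third part of the sample.

**Theorem 1 (Asymptotic normality).** *Assume A3, A4, $p=O(n)$ and $s=o(n^{2/3}/\log n)$. Then $\hat\sigma_{ij}=O_{\mathbb P}(1)$ and*
$$\lim_{n\to\infty}\ \sup_{\Theta\in\mathcal G_{ij}(s)}\ \sup_{z}\ \big|\mathbb P\big(\sqrt m(\hat T_{ij}-\Theta_{ij})/\hat\sigma_{ij}\le z\big)-\Phi(z)\big|=0 .$$

Thus $\hat T_{ij}\pm\Phi^{-1}(1-\alpha/2)\hat\sigma_{ij}/\sqrt m$ is an asymptotically honest interval of length $O_{\mathbb P}(n^{-1/2})$.

### 3.1 Rates of convergence

For the rest of Section 3, the data are Gaussian and $p\ge n$. Conditioning on the design then gives a more direct estimator.

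Let $B=\{i,j\}$. In the second and third parts of the sample, let $Y$ contain the columns in $B$, and let $Z$ contain the others. Then $Y=Z\beta+\eta$, where $\beta=-\Theta_{B^cB}\Theta_{BB}^{-1}$. The rows of $\eta$ are i.i.d. $\mathcal N(0,\Theta_{BB}^{-1})$ and independent of $Z$.

Define $\hat\beta$ by substituting $\hat\theta_i,\hat\theta_j$ for $\Theta_i,\Theta_j$. Let $\hat A$ minimize
$$\mathcal Q(A)=\sqrt n\,\|A\|+\epsilon^2\|Z^TAZ\|_{(s)}$$
over symmetric $2m\times2m$ matrices of trace one, and set
$$\tilde T=\{(Y-Z\hat\beta)^T\hat A(Y-Z\hat\beta)\}^{-1}.$$

**Theorem 2 (Rates of convergence).** *Under A2, uniformly over $\mathcal G_{ij}(s)$,*
$$\tilde T_{ij}-\Theta_{ij}=O_{\mathbb P}\Big(\min\Big\{n^{-1/2}+\epsilon^2,\ \sqrt{p/n}\,\big(n^{-1/2}+\epsilon^3\big)\Big\}\Big).$$

### 3.2 Optimality

Fix $\alpha\in(0,1/2)$. For a class $\mathcal C$, define the optimal half-length
$$\mathcal R(\mathcal C)=\inf\Big\{r:\ \text{some estimator }\hat T\text{ has }\sup_{\Theta\in\mathcal C}\mathbb P(|\hat T-\Theta_{ij}|>r)\le\alpha\Big\}.$$

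**Theorem 3 (Lower bounds).** *Let $3\le s\le n\le p$, with $n$ sufficiently large.*

*(a) $\mathcal R(\mathcal G(s))\ge c\,\{n^{-1/2}+\min(s,\sqrt p)/n\}$.*

*(b) For every $\delta\in(0,1)$ there is $\Gamma$ such that, if $n\ge\Gamma$ and $p\ge\Gamma n$, then*
$$\mathcal R(\mathcal G_{ij}(s))\ge n^{-\delta}\min\Big\{\frac sn,\ \frac{\sqrt p\,s^{3/2}}{n^2}\Big\},\qquad \mathcal R(\mathcal G(s))\ge n^{-\delta}\Big(\frac sn\Big)^{3/2}.$$

Part (a) is standard; compare Ren et al. (2015) and Verzelen and Gassiat (2018). The new bounds are those in (b). Combining the three theorems gives the following.

**Corollary 1.**

*(i) If $\sqrt p\le s\le n^{2/3}/\log p$, then $\mathcal R(\mathcal G(s))\asymp\mathcal R(\mathcal G_{ij}(s))\asymp\sqrt p/n$.*

*(ii) If $p\asymp n^a$ and $s\asymp n^b$ with $0<b<1<a$, then*
$$\frac{\log\mathcal R(\mathcal G_{ij}(s))}{\log n}\longrightarrow\max\Big\{-\frac12,\ \min\Big(b-1,\ \frac a2-1+\Big(\frac{3b}2-1\Big)_+\Big)\Big\}.$$

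*(iii) Let $s\asymp n^b$. If $1/2<b<2/3$, then $\mathcal R(\mathcal G(s))=O(n^{-1/2})$ if and only if $p=O(n)$. If $2/3<b<1$, there is $\Gamma$ such that $\sqrt n\,\mathcal R(\mathcal G(s))\to\infty$ whenever $p\ge\Gamma n$.*

## 4 Further comparison to previous work

For $i=j$, the quantity $1/\Theta_{jj}$ is the noise variance in a sparse regression with unknown, well-conditioned design covariance. Compare Corollary 1 with the known-covariance rates of Verzelen and Gassiat (2018). The covariance being unknown does not affect the exponent until $s$ exceeds both $\sqrt p$ and $n^{2/3}$. Beyond that point it does.

The correction in (1) is of the second-order type developed by Robins et al. (2008); see Chetverikov et al. (2026) for a second-order version of the double Lasso. What we add is the calibration of $M$ on sparse vectors only. Choosing weights by optimizing over the design follows Javanmard and Montanari (2014) and, for quadratic forms, Janson et al. (2017).

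The lower bounds use Lindeberg's replacement method and two known forms of moment matching. Verzelen and Gassiat (2018) and Kong and Valiant (2018) match spectral moments in dense models. Comminges et al. (2021) confound a sparse signal with additional Gaussian noise. Our priors have to do both at once.

## 5 Conclusions

Honest root-$n$ inference is possible up to sparsity $n^{2/3}$ when $p=O(n)$, and this exponent is sharp.

Several questions remain. The estimators search over sparse supports, and we do not know whether the rates are attainable in polynomial time. We make no claim of asymptotic efficiency. Theorem 2 is proved only for Gaussian data, and Theorem 3(b) does not identify logarithmic factors. On the smaller class $\mathcal G(s)$, with $p/n$ growing polynomially and $s>\max(\sqrt p,n^{2/3})$, our bounds can still differ by a factor of up to $n^{o(1)}\sqrt{p/n}$.

# Supplementary material

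Throughout, $n$ is sufficiently large. We write $x\lesssim y$ for $|x|\le C(\log n)^Cy$.

## 6 Preliminary results

**Lemma 3.** *Assume A1–A3. Let $\hat\Sigma$ be computed from $n'\le n$ rows, put $D=\hat\Sigma-\Sigma$, and let $F,F'$ be fixed matrices. With probability at least $1-Cn^{-2}$, we have $\|\hat\Sigma\|\le C(p+n)/n'$ and*
$$|(Fx)^TDF'x'|\le C(n/n')\,\epsilon\,\|Fx\|\|F'x'\|\quad\text{for all $4s$-sparse }x,x'.$$

*Proof.* For fixed unit vectors $u,v$, Bernstein's inequality gives $|u^TDv|\le C(\sqrt{z/n'}+z/n')$ with probability at least $1-2e^{-z}$. For the first claim, apply this to a $1/4$-net of the sphere with $z=C(p+n)$. For the second, use nets in the images under $F$ and $F'$ of all $4s$-dimensional coordinate subspaces, with $z=Cn\epsilon^2$. ∎

**Lemma 4.** *Fix $d$ and $K$, and let $\mathsf P$ be $\mathcal N(0,I_d)$ or the uniform law on $[-1,1]$. Given numbers $b_r$ for the multi-indices $|r|\le K$, there is a function $\psi$ with $\int x^r\psi\,d\mathsf P=b_r$ and $\sup|\psi|\le C\max|b_r|$.*

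*Proof.* Take $\psi$ to be a polynomial of degree $K$ times the indicator of the unit ball. The coefficients solve a linear system with a fixed positive definite Gram matrix. ∎

## 7 Proofs for Section 3

Write $D_r=\hat\Sigma_r-\Sigma$. If $\Theta_j$ is $s$-sparse, the definition of $\hat\theta_j$ gives $\frac12\Delta_j^T\hat\Sigma_1\Delta_j\le\Delta_j^TD_1\Theta_j$. Since $\|\Delta_j\|\le2L$, this implies $\|\Delta_j\|^2\le C\|D_1\|_{(s)}\|\Delta_j\|$. By Lemma 3, with probability tending to one,
$$\|\Delta_j\|\le C\epsilon.\tag{2}$$

*Proof of Lemma 1.* Put $R=I-(I-\Sigma/L)^\ell$. Then $0\preceq I-R\preceq I/4$, so
$$\|G_t-RG_tR\|\le\|(I-R)G_t\|+\|RG_t(I-R)\|\le L2^{-t-1}.\tag{3}$$
If every batch covariance of stage $t$ is replaced by $\Sigma$, both $\Sigma N_t\Sigma$ and $S_\ell N_tS_\ell'$ become $RG_tR$. In each of the finitely many products involved, a batch occurs at most once. Replace the batches one at a time, and apply Lemma 3 conditionally on $G_t$ and the other batches. With probability tending to one, for all $t<T$,
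$$\|\Sigma N_t\Sigma-RG_tR\|_{(s)}\vee\|S_\ell N_tS_\ell'-RG_tR\|_{(s)}\le\epsilon_t:=C(t+1)^{4\ell}2^{-t}\epsilon,$$
and $\|N_t\|\le C(t+1)^{4\ell}2^{-t}$. The last bound gives $\|M\|\le C$.

By (3), $G_t-RG_tR$ is feasible in the definition of $G_{t+1}$. Hence $\|G_{t+1}-(G_t-RG_tR)\|_{(s)}\le2\epsilon_t$, and so $\|\Sigma N_t\Sigma-(G_t-G_{t+1})\|_{(s)}\le3\epsilon_t$. Summing over $t$,
$$\|\Sigma M\Sigma-\Sigma\|_{(s)}\le3\sum_t\epsilon_t+\|G_0-\Sigma\|_{(s)}+\|G_T\|\le C\epsilon,$$
because $\|G_0-\Sigma\|_{(s)}\le2\|D_1\|_{(s)}$ and $\|G_T\|\le L/n$. ∎

*Proof of Lemma 2.* From (1),
$$w_i-\Theta_i=(M\Sigma-I)\Delta_i-MD_2\hat\theta_i\tag{4}$$
and $\hat T_{ij}-\Theta_{ij}=-w_i^TD_3\hat\theta_j+\Delta_j^T\Sigma(w_i-\Theta_i)$. The last term equals
$$\Delta_j^T(\Sigma M\Sigma-\Sigma)\Delta_i-\Delta_j^T\Sigma MD_2\hat\theta_i.$$
The first summand is $O_{\mathbb P}(\epsilon^3)$ by (2) and Lemma 1. The second is $O_{\mathbb P}(\epsilon/\sqrt n)$, since $D_2$ is independent of $(M,\hat\theta_i,\hat\theta_j)$. ∎

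*Proof of Theorem 1.* The remainder in Lemma 2 is $o_{\mathbb P}(n^{-1/2})$. With probability tending to one, $\|w_i\|\le C$. Conditionally on the other three parts, $w_i^TD_3\hat\theta_j$ is then an average of $m$ centred i.i.d. variables with bounded fourth moments. Let $v^2$ be their variance. We have $\hat\sigma_{ij}^2-v^2=o_{\mathbb P}(1)$, so by the Berry–Esseen theorem it suffices to bound $v$ away from zero.

By A3 there is a deterministic matrix $Q$ with $\|Q\|\le C$ and
$$\operatorname{cov}(x^TX_1X_1^Tx',\ \Theta_i^TX_1X_1^T\Theta_j)=x^TQx'\quad\text{for all }x,x'.$$
By (2), (4) and the independence of $D_2$, we have $w_i^TQ\hat\theta_j=\sigma_{ij}^2+O_{\mathbb P}(\epsilon)$. Cauchy–Schwarz gives $v\sigma_{ij}\ge w_i^TQ\hat\theta_j$. Hence $v\ge\omega-o_{\mathbb P}(1)$. ∎

### 7.1 Proofs for Section 3.1

*Proof of Theorem 2.* The columns of $\Delta=\beta-\hat\beta$ are $4s$-sparse, and $\|\Delta\|=O_{\mathbb P}(\epsilon)$ by (2). We have
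$$\tilde T^{-1}-\Theta_{BB}^{-1}=(\eta^T\hat A\eta-\Theta_{BB}^{-1})+(\eta^T\hat AZ\Delta+\Delta^TZ^T\hat A\eta)+\Delta^TZ^T\hat AZ\Delta .$$
Conditionally on $(Z,\Delta)$, the first two terms are centred. Their entries have standard deviations at most $C\|\hat A\|_F$ and $C\|\hat A\|\|Z\Delta\|$. All three terms are therefore $O_{\mathbb P}(\mathcal Q(\hat A))$.

The choice $A=I/(2m)$ gives $\mathcal Q(\hat A)=O_{\mathbb P}(n^{-1/2}+\epsilon^2)$. This is $o_{\mathbb P}(1)$, so the error bound is preserved under inversion.

For the second rate, split $Z$ into halves $Z_1,Z_2$. Let $\Sigma_Z$ be the covariance of a row of $Z$, and put $E_r=Z_r^TZ_r/m-\Sigma_Z$. Consider
$$A^*=\frac I{2m}-\frac1{2m^2}\begin{pmatrix}0&Z_1\Sigma_Z^{-1}Z_2^T\\ Z_2\Sigma_Z^{-1}Z_1^T&0\end{pmatrix}.$$
This matrix has trace one. Conditioning on $Z_2$, whose rank is at most $m$, gives $\|Z_1\Sigma_Z^{-1}Z_2^T\|=O_{\mathbb P}(\sqrt m\|Z_2\|)=O_{\mathbb P}(\sqrt{np})$. So $\sqrt n\|A^*\|=O_{\mathbb P}(\sqrt p/n)$. Moreover,
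$$-2Z^TA^*Z=E_1+E_2+E_1\Sigma_Z^{-1}E_2+E_2\Sigma_Z^{-1}E_1 .$$
Uniformly over $4s$-sparse unit vectors $x$, we have $\|E_2x\|\le\|Z_2\|\|Z_2x\|/m+L=O_{\mathbb P}(\sqrt{p/n})$. Lemma 3, applied conditionally on $Z_2$, now gives $\|Z^TA^*Z\|_{(s)}=O_{\mathbb P}(\epsilon\sqrt{p/n})$. Since $\mathcal Q(\hat A)\le\mathcal Q(A^*)$, the result follows. ∎

### 7.2 Proofs for Section 3.2

We may assume $L\le2$. Part (b) of Theorem 3 rests on two propositions, proved in Sections 8 and 9.

**Proposition 1.** *Fix $\zeta\in(0,1/20)$ and put $\kappa=n^{-\zeta}$. There is an integer $C_0$ with the following property. Let $n^{2/3}\le k\le n^{1-4\zeta}$ and $C_0n\le q\le n^2/k$. Then there are priors $\Pi_0,\Pi_1$ on $(q+1)\times(q+1)$ matrices satisfying A1 and $\|\Theta_1\|_0\le2k+1$, such that:*

- *$\Theta_{11}=1+ht$ under $\Pi_h$, where $\kappa^5\le t\,n^2/(\sqrt q\,k^{3/2})\le1$;*
- *the two mixture laws of the sample are at total variation distance $o(1)$, uniformly in $k$ and $q$.*

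**Proposition 2.** *If $q=C_0n$, these priors can be modified so that every column has $O(\kappa^{-2}k)$ non-zero entries. The modified priors satisfy A1 and $\Theta_{11}-1-ht\lesssim n^{-1/2}$, and their mixtures remain at distance $o(1)$.*

*Proof of Theorem 3.* We use Le Cam's method. If two priors separate the target by $t$ and their mixtures are at distance less than $1-2\alpha$, then $\mathcal R\ge t/2$.

It suffices to treat $\Theta_{11}$ in dimension $q+1\le p-1$ and to pad with an identity block. For $i\ne j$, rotate the first coordinate and one padding coordinate by $45^\circ$. This produces the off-diagonal entry $(\Theta_{11}-1)/2$ and increases the sparsity bounds by at most one.

(a) Comparing $I$ with $I+cn^{-1/2}e_1e_1^T$ gives the first term. For the second, take $q=p-2$ and $k=\min(s-2,\lfloor\sqrt q\rfloor)$. Let $x\in\mathbb R^q$ equal $c/\sqrt n$ on a uniformly random set $S$ of size $k$, and zero elsewhere. The covariance $\begin{pmatrix}1&x^T\\x&I\end{pmatrix}$ has an inverse with $(k+1)$-sparse columns and $\Theta_{11}\ge1+c^2k/n$. Let $(x',S')$ be an independent copy. The $\chi^2$-divergence of the mixture from the identity model satisfies
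$$1+\chi^2=\mathbb E(1-x^Tx')^{-n}\le\mathbb Ee^{2c^2|S\cap S'|}\le\exp\{(e^{2c^2}-1)k^2/q\}.$$
This is close to one for small $c$.

(b) Take $\zeta=\delta/20$. If $s\le n^{2/3+5\zeta}$, both bounds follow from (a). Otherwise put $k=\lfloor\kappa^4s\rfloor$. Proposition 1 with $q=\min(p-2,\lfloor n^2/k\rfloor)$ gives
$$t\ge c\kappa^{11}\min\{s/n,\ \sqrt p\,s^{3/2}/n^2\},$$
which proves the first bound. With $q=C_0n$ we have $t\ge c\kappa^{11}(s/n)^{3/2}$. If $\kappa t\ge n^{-1/2}$, Proposition 2 gives $\mathcal R(\mathcal G(s))\ge t/4$. If not, (a) gives $\mathcal R(\mathcal G(s))\ge c\kappa t$. ∎

## 8 Proof of Proposition 1

Symbols introduced from here on are local to Sections 8 and 9. Write the sample as $(y,X)$, with $y\in\mathbb R^n$ and $X\in\mathbb R^{n\times q}$. Put
$$W=XX^T/q,\qquad\rho=k/q,\qquad\tau=\frac\kappa n\sqrt{\frac qk},\qquad K=\lceil20/\zeta\rceil .$$
Note that $n^{-1/4}\le\tau k\le\kappa$.

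Increasing $\Theta_{11}$ by $t$ multiplies the unnormalized likelihood by $e^{-t\|y\|^2/2}$. We choose the priors so that integrating out the other entries cancels this factor.

### 8.1 Two algebraic identities

Let $\mathcal I=[1-10\sqrt{n/q},\,1+10\sqrt{n/q}]$, which lies in $[3/4,5/4]$ for large $C_0$. Let $\bar w$ be the projection of $w$ onto $\mathcal I$. Let $w_1,\dots,w_n$ be the eigenvalues of $W_0=Z_0Z_0^T/q$, where $Z_0$ is an $n\times q$ standard Gaussian matrix. Define a probability measure on $\mathcal I$ by
$$\nu(f)=\mathbb E\sum_i\bar w_if(\bar w_i)\Big/\mathbb E\sum_i\bar w_i .$$
Choose $\beta\in[1/2,2]$ so that $\phi(w)=w^{-2}-\beta w^{-1}$ has $\nu(\phi)=0$.

**Lemma 5.** *Let $m_*=(L-1)/8$. For large $C_0$ there are $J=O(\log n)$, numbers $m_j\in(0,m_*]$, and functions*
$$f_\pm(w)=\sum_{j=1}^J\frac{\alpha_j^\pm w}{1+m_jw}-b_\pm,\qquad\alpha_j^\pm\ge0,\quad\sum_j\alpha_j^\pm\le1,\quad0\le b_\pm\le2,$$
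*such that $\nu(f_\pm)=0$ and, on $\mathcal I$,*
$$|f_\pm|\le C\sqrt{n/q},\qquad|w^2(f_+-f_-)(w)+\kappa\beta w-\kappa|\le4\kappa n^{-2}.\tag{5}$$

*Proof.* Let $m_j=m_*j/J$ and $Q(w)=\prod_j(1+m_jw)$. Let $P$ be the Taylor polynomial of degree $J$ of $Q\phi$ at $1$. By Cauchy's estimate on $|w-1|\le1/2$, the $r$-th Taylor coefficient is at most $8\cdot2^{J+r}$ in absolute value. Hence $|P/Q-\phi|\le(C\sqrt{n/q})^J$ on $\mathcal I$.

Partial fractions give $P/Q=P(0)+\sum_jr_jw/(1+m_jw)$, with
$$|r_j|=\frac{m_j^J\,|P(-1/m_j)|}{\prod_{i\ne j}|m_j-m_i|}.$$
The numerator is at most $C^J$ and the denominator is at least $(m_*/2e)^{J-1}$. So $\sum_j|r_j|\le C_1^J$ for some $C_1=C_1(L)>1$.

Take $J=\lfloor\zeta\log n/\log C_1\rfloor$, and then take $C_0$ so large that $|P/Q-\phi|\le n^{-2}$ on $\mathcal I$. Set $\alpha_j^\pm=\kappa\max(\pm r_j,0)$, and choose $b_\pm$ to make $\nu(f_\pm)=0$. Then $f_+-f_-=\kappa(P/Q-\nu(P/Q))$, which gives the second bound. The first holds because $f_\pm$ is $1$-Lipschitz and has a zero in $\mathcal I$. ∎

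Let $a$ range over the triples $(\pm,\lambda_a,\sigma_a)$ in which $\lambda_a$ and $\sigma_a\log n$ belong to $\{0,\frac1{K+1},\dots,1\}$. There are $d=2(K+2)^2$ such triples. Write
$$f_a(w)=\lambda_af_\pm(w)=\sum_j\frac{\alpha_{aj}w}{1+m_jw}-b_a .$$
For any $n\times n$ matrix $N$, put $N_a=N+\sigma_akW$.

For each sign, $\sum_{r=0}^KN_a(\tau f_a(W)N_a)^r$ is a polynomial of degree at most $K+1$ in each of $\lambda_a$ and $\sigma_a$. The coefficient of $\lambda_a\sigma_a^2$ is $\tau k^2W^2f_\pm(W)$, and the coefficient of $\lambda_a^0\sigma_a$ is $kW$. Lagrange interpolation extracts these coefficients. It gives numbers $g_a$, independent of $N$ and $W$, with $|g_a|\le g:=C\log^2n$ and
$$\sum_ag_a\sum_{r=0}^KN_a(\tau f_a(W)N_a)^r=\tau k^2\{W^2(f_+-f_-)(W)+\kappa\beta W\}.\tag{6}$$
Choose $\gamma_{a0},\gamma_{a1}\in[0,1]$ with $\gamma_{a1}^2-\gamma_{a0}^2=g_a/g$, and set
$$t=\frac{\kappa^3\tau k^2}{gn}=\frac{\kappa^4}{g}\cdot\frac{\sqrt q\,k^{3/2}}{n^2}.$$

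### 8.2 The priors

We define two laws for a labelled vector $(\iota,\xi)\in\{0,1\}\times\mathbb R^d$. In both, $\iota$ is Bernoulli$(\rho)$.

- Under the *dense* law $\mu'$, the vector $\xi$ given $\iota$ is $\mathcal N(0,\iota I+\rho\operatorname{diag}(\sigma_a))$.
- Under the *sparse* law $\mu$, we have $\xi=0$ if $\iota=0$. If $\iota=1$, then $\xi$ has density $1+\psi$ with respect to $\mathcal N(0,I)$.

For $\psi=0$, the moments of $\xi$ up to order $2K$ differ by $O(\rho/\log n)$. By Lemma 4 we can make them equal, with $\sup|\psi|=O(1/\log n)$.

Let $V$ be the $q\times d$ matrix with independent rows $\xi_l$, carrying labels $\iota_l$. Denote its columns by $v_a$, and put $S=\{l:\iota_l=1\}$. Under $\pi_l$, the first $l$ rows have law $\mu'$ and the others have law $\mu$. Define
$$\mathcal V=\{\tfrac k2\le|S|\le2k,\ \tfrac k2I\preceq V^TV\preceq2kI\},\qquad\mathcal L=\{\max_l\|\xi_l\|\le\log n\}.$$
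Define $\mathcal V^\circ$ like $\mathcal V$, with $2/3$ and $3/2$ in place of $1/2$ and $2$. Bernstein's inequality and Gaussian tail bounds give, for every $l$,
$$\pi_l(\mathcal V^\circ)\ge1-e^{-ck},\qquad\pi_l(\mathcal L)=1-o(1).\tag{7}$$

Let $U$ have independent $\mathcal N(0,I_q/q)$ columns $u_{aj}$. For $h=0,1$, set
$$\Theta^{(h)}=\begin{pmatrix}1+ht&-\theta_h^T\\-\theta_h&\Omega\end{pmatrix},\qquad\theta_h=\frac\kappa{\sqrt n}\sum_a\gamma_{ah}v_a,$$
$$\Omega=I+\sum_a\tau b_av_av_a^T+\sum_{a,j}\Big\{m_ju_{aj}u_{aj}^T-\sqrt{\tau\alpha_{aj}}\,(u_{aj}v_a^T+v_au_{aj}^T)\Big\}.$$
Let $P_V$ be the projection onto the column space of $V$, and put
$$\mathcal U=\{\|U\|\le2,\ \|P_VU\|\le\sqrt{\tau k}\log n\}.$$
On $\mathcal V\cap\mathcal U$, the sum $\sum m_ju_{aj}u_{aj}^T$ lies between $0$ and $4m_*I$. The rest of $\Theta^{(h)}-I$ has norm $o(1)$. So A1 holds with a fixed margin. Under $\pi_0$, the vector $\theta_h$ is supported on $S$.

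Let $\Pi_h$ be the law of $\Theta^{(h)}$ when $(V,U)$ has density proportional to
$$(\det\Theta^{(h)})^{-n/2}\,\mathbf 1_{\mathcal V\cap\mathcal L\cap\mathcal U}$$
with respect to the product of $\pi_0$ and the Gaussian law of $U$. The determinant cancels the one in the likelihood. The joint density of parameters and data is therefore proportional to
$$\mathbf 1_{\mathcal V\cap\mathcal L\cap\mathcal U}\,\exp\{-\tfrac12(1+ht)\|y\|^2+y^TX\theta_h-\tfrac12\operatorname{tr}X\Omega X^T\}.\tag{8}$$

Call two finite measures *equivalent* if the total variation of their difference is $o(1)$ times their mass. It remains to show that the data marginals of (8) for $h=0$ and $h=1$ are equivalent.

### 8.3 Integrating out $U$

First restrict (8) to the event
$$\mathcal B=\{\|y\|^2\le4n,\ \operatorname{spec}W\subset\mathcal I,\ |\operatorname{tr}Wf_\pm(W)|\le n\sqrt\rho\}.$$
This gives an equivalent measure, because $\mathcal B$ has probability $1-o(1)$ for each admissible $(V,U)$.

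To check this, write $X=Z_0\Sigma_X^{1/2}$, where $\Sigma_X-I$ has rank $O(\log n)$ and norm at most one. With probability $1-o(1)$, we have $\|W_0-I\|\le4\sqrt{n/q}$, and $W-W_0$ has rank $O(\log n)$ and norm at most $2n/q$. The sum $\sum_i\bar w_if_\pm(\bar w_i)$ has mean zero, and it is a $C\sqrt{n/q}$-Lipschitz function of $Z_0$. Gaussian concentration and Lidskii's inequality give $\operatorname{tr}Wf_\pm(W)=O_{\mathbb P}(\log n)$, whereas $n\sqrt\rho\ge k$.

Next remove $\mathbf 1_{\mathcal U}$. Given $(V,y,X)$, the $u_{aj}$ are then independent and Gaussian, with covariances $(qI+m_jX^TX)^{-1}\preceq I/q$. Their means are
$$\sqrt{\tau\alpha_{aj}}\,(qI+m_jX^TX)^{-1}X^TXv_a .$$
On $\mathcal V\cap\mathcal B$, the matrix of means has Frobenius norm $O(\sqrt{\tau k})$. The centred part has $O(\log n)$ columns, so its norm is at most $1+o_{\mathbb P}(1)$, and its image under $P_V$ has norm $O_{\mathbb P}(\sqrt{\log n/q})$. Thus $\mathcal U$ has conditional probability $1-o(1)$, uniformly, and the new measure is again equivalent.

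Since $Xu_{aj}\sim\mathcal N(0,W)$ under the Gaussian law, integration over $U$ gives the data density
$$\mathbf 1_{\mathcal B}\;e^{-\frac q2\operatorname{tr}W}\prod_j\det(I+m_jW)^{-d/2}\;\cdot\;e^{-\frac12(1+ht)\|y\|^2}\int_{\mathcal V\cap\mathcal L}e^{H_h}\,d\pi_0,\tag{9}$$
where
$$H_h=y^TX\theta_h+\tfrac12\sum_av_a^TF_av_a,\qquad F_a=\tau X^Tf_a(W)X .$$
Under Lebesgue measure, conditionally on $W$, we have $X=\sqrt q\,W^{1/2}O$. Here $O$ is uniform on the $n\times q$ matrices with orthonormal rows. From now on fix $(y,W)\in\mathcal B$. All estimates are uniform in this choice. We write $H$ for either $H_h$.

### 8.4 Typical configurations

Call $X$ *regular* if, for all $a$ and all sets $S$ with $|S|\le2k$,
$$\|X_S\|\le\sqrt n\log n,\qquad\|X_S^Ty\|\le\sqrt{nk}\log n,\qquad\|(F_a)_{SS}\|\le\kappa\log^2n .$$
This notion does not depend on $h$.

**Lemma 6.** *Fix $V\in\mathcal V$, and give $O$ the density proportional to $e^H$. With probability at least $1-n^{-10}$, $X$ is regular and, if also $V\in\mathcal L$,*
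$$(X^Ty)_l\lesssim\sqrt n,\qquad(F_av_a)_l\lesssim\kappa\qquad\text{for all }l,a.\tag{10}$$

*Proof.* First let $O$ be uniform. For a fixed unit vector $x$ and $z\ge1$, with probability at least $1-Ce^{-z}$,
$$\|Xx\|^2\le C(n+z),\qquad|y^TXx|\le C\sqrt{nz},\qquad|x^TF_ax|\le C\kappa(1+z/k).\tag{11}$$
For $z>q/16$ these bounds hold deterministically, since $\|F_a\|\le C\tau\sqrt{nq}$. For smaller $z$, represent $Ox$ as the first $n$ coordinates of $G/\|G\|$, with $G\sim\mathcal N(0,I_q)$. We have $\|G\|^2\ge q/2$ except with probability $e^{-q/16}$. The first two bounds are then Gaussian tail bounds. For the third, (5), the trace condition in $\mathcal B$ and the Hanson–Wright inequality give
$$|x^TF_ax|\le C\tau\big(n\sqrt{k/q}+n\sqrt{z/q}+z\sqrt{n/q}\big)\le C\kappa(1+z/k).$$

By (11), $|H|\le C\kappa(k+z)$ with probability at least $1-Ce^{-z}$. Thus $\mathbb Ee^{2|H|}=e^{o(k)}$. By Cauchy–Schwarz, an event of uniform probability at most $e^{-k}$ has tilted probability at most $e^{-k/3}$.

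Apply (11) with $z=Ck\log n$ to nets of the coordinate subspaces and of the column space of $V$. Under the tilted law, with probability at least $1-e^{-k/3}$, $X$ is regular and the same three bounds hold on the column space of $V$. On that event, each vector $\chi\in\{X^Ty/\sqrt n,\ F_av_a/\kappa\}$ satisfies
$$\|P_V\chi\|\lesssim\sqrt k,\qquad\|\chi\|\lesssim\sqrt q.$$
Here we used $\|F_av_a\|\le\tau\|X\|\|f_a(W)\|\|Xv_a\|\lesssim\tau n\sqrt k=\kappa\sqrt q$.

On $\mathcal V\cap\mathcal L$ we have $\|P_Ve_l\|^2=\xi_l^T(V^TV)^{-1}\xi_l\lesssim1/k$. So the coordinates of $P_V\chi$ are $\lesssim1$. The tilted law is invariant under $X\mapsto XR$ for orthogonal $R$ with $RV=V$. Hence $\chi-P_V\chi$ has a uniformly distributed direction in a space of dimension $q-d$. Its coordinates are $\lesssim1$ except with probability $O(n^{-11})$. ∎

We next integrate over $V$. For $v\sim\mathcal N(0,\Lambda)$ and $B=\Lambda^{1/2}F\Lambda^{1/2}$ with $\|B\|<1$,
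$$\mathbb Ee^{x^Tv+v^TFv/2}=\det(I-B)^{-1/2}\exp\Big\{\tfrac12\sum_{r\ge0}x^T\Lambda^{1/2}B^r\Lambda^{1/2}x\Big\}.\tag{12}$$
Let $P_S$ denote the projection onto the coordinates in $S$.

**Lemma 7.** *Let $X$ be regular and $|S|\le2k$. Let $\Lambda$ be diagonal with $0\preceq\Lambda\preceq P_S+\rho I$, and put $B=\Lambda^{1/2}F_a\Lambda^{1/2}$. Then*
$$\|B\|\lesssim\kappa,\qquad|\operatorname{tr}B|+\|B\|_F^2\lesssim\kappa k,\qquad y^TX\Lambda X^Ty\lesssim nk.\tag{13}$$
*Moreover, for every $l$,*
$$\int_{\{|S|\le2k\}\setminus\mathcal V^\circ}e^H\,d\pi_l\le e^{-ck}\int_{\mathcal V\cap\mathcal L}e^H\,d\pi_l .\tag{14}$$

*Proof.* The $S\times S$ block of $B$ has norm $\lesssim\kappa$. The off-diagonal blocks have norm at most $C\sqrt\rho\,\tau\|X\|\|f_a(W)\|\|X_S\|\lesssim\kappa$. These blocks have rank at most $2k$. The remaining block has rank at most $n$ and norm at most $\rho\|F_a\|\le C\kappa\sqrt{k/n}$. Also $\operatorname{tr}\Lambda\le3k$, $(F_a)_{ll}\lesssim\kappa$ and $\rho\|X^Ty\|^2\le Cnk$. This proves (13).

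Given $S$, the law $\pi_l$ is bounded by $(1+\sup|\psi|)^{2k}=e^{o(k)}$ times a Gaussian law under which the $v_a$ are independent, with covariances of the stated form. Use (12), (13) and $|\log\det(I-B)|\le|\operatorname{tr}B|+\|B\|_F^2$ for $\|B\|\le1/2$. This gives
$$\int_{|S|\le2k}e^{\pm2H}d\pi_l\le e^{o(k)}.$$
By (7) and Cauchy–Schwarz, the left side of (14) is at most $e^{-c'k}$ for some $c'>0$, and the integral on the right is at least $e^{-o(k)}$. ∎

### 8.5 Replacing sparse rows by dense rows

Let $\mathbb M_l=\mathbf 1_{\mathcal V\cap\mathcal L}\,e^H\,d\pi_l\,dO$. As a function of row $l$,
$$H=H^{(l)}+\sum_a\{\eta_a\xi_{la}+\tfrac12(F_a)_{ll}\xi_{la}^2\},\qquad\eta_a=\frac{\kappa\gamma_{ah}}{\sqrt n}(X^Ty)_l+\sum_{l'\ne l}(F_a)_{ll'}\xi_{l'a},$$
where $H^{(l)}$ and $\eta_a$ do not involve that row. Let $\mathcal E_l$ be the event that

- all $|\eta_a|$ and $|(F_a)_{ll}|$ are at most $\kappa^{3/4}$, and
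- $\mathcal V\cap\mathcal L$ holds for every value of $(\iota_l,\xi_l)$ with $\|\xi_l\|\le\log n$.

This event does not depend on row $l$. It holds whenever $V\in\mathcal V^\circ\cap\mathcal L$, $X$ is regular and (10) holds. By Lemma 6 and (14), its complement has relative mass at most $2n^{-10}$ under both $\mathbb M_{l-1}$ and $\mathbb M_l$.

On $\mathcal E_l$, for $\|\xi_l\|\le\log n$, we have $|H-H^{(l)}|\le\kappa^{1/2}$. Up to $O(\kappa^{K/2})=O(n^{-10})$, the function $e^{H-H^{(l)}}$ is then a polynomial in $\xi_l$ of degree $2K$ with bounded coefficients. The moments of $\mu$ and $\mu'$ agree to this order, and truncation at $\log n$ changes them by $O(e^{-c\log^2n})$. So the two integrals over row $l$ are $1+o(1)$ and differ by $O(n^{-10})$.

Therefore the $O$-marginals of $\mathbb M_{l-1}$ and $\mathbb M_l$ differ by $O(n^{-10})$ relative to their mass. Since $q\le n^2$, the $O$-marginals of $\mathbb M_0$ and $\mathbb M_q$ are equivalent.

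We may also drop $\mathbf 1_{\mathcal L}$ from $\mathbb M_q$. Indeed, $\int e^HdO$ depends on $V$ only through $V^TV$. Under $\mathbf 1_{\mathcal V}e^Hd\pi_q\,dO$, the law of $V$ given $S$ is thus invariant under separate rotations of $\mathbb R^S$ and $\mathbb R^{S^c}$. Both spaces have dimension at least $k/2$, and $\|v_a\|^2\le2k$. Hence $\mathcal L$ has relative mass $1-o(1)$.

Finally, restrict to regular $X$ by Lemma 6, and remove the constraint on $V^TV$ by (14). We have shown that, up to equivalence, the integral in (9) can be replaced by
$$\mathbf 1\{X\text{ regular}\}\sum_{k/2\le|S|\le2k}\pi_q(S)\;\mathbb E_{\pi_q}[e^{H_h}\mid S].\tag{15}$$

### 8.6 The cancellation

Under $\pi_q$, given $S$, the $v_a$ are independent $\mathcal N(0,\Lambda_a)$ with $\Lambda_a=P_S+\rho\sigma_aI$. We have
$$X\Lambda_aX^T=X_SX_S^T+\sigma_akW,$$
which is the matrix $N_a$ in (6) for $N=X_SX_S^T$.

Apply (12). The determinants do not depend on $h$, and by (13) the terms with $r>K$ sum to $o(1)$. Using (6) and then (5),
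$$\begin{aligned}\log\frac{\mathbb E_{\pi_q}[e^{H_1}\mid S]}{\mathbb E_{\pi_q}[e^{H_0}\mid S]}&=\frac{\kappa^2}{2gn}\sum_ag_a\sum_{r=0}^Ky^TN_a(\tau f_a(W)N_a)^ry+o(1)\\&=\frac{\kappa^2\tau k^2}{2gn}\,y^T\{W^2(f_+-f_-)(W)+\kappa\beta W\}y+o(1)\\&=\frac t2\|y\|^2+o(1).\end{aligned}$$
This holds uniformly in $S$ and in regular $X$. It cancels the factor $e^{-t\|y\|^2/2}$ in (9). After the replacement (15), the two data densities therefore have ratio $1+o(1)$. ∎

## 9 Proof of Proposition 2

Let $q=C_0n$. Put $\varrho=\kappa^{-2}k/n\le\kappa^2$ and $\eta_0=n^{-3/4}k^{-1/4}$. Say that $\Theta=I+A$ has property $\mathrm P(\eta)$ if:

- the rows of $A$ have norm $\lesssim\sqrt{k/n}$, and its entries are $\lesssim k/n$;
- $A=G+R$ with $G,R$ symmetric, where $G$ has $O(\varrho n)$ non-zero entries per row, and $R$ has zero diagonal and entries bounded by $\eta$.

We remove the dense part $R$ in a bounded number of rounds. The implicit constants may grow from round to round.

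**Initial matrices.** The prior of $U$ given $V$ is invariant under rotations fixing $V$. So with probability $1-o(1)$ the entries of $U-P_VU$ are $\lesssim n^{-1/2}$. On $\mathcal V\cap\mathcal L\cap\mathcal U$, the entries of $P_VU$ are $\lesssim\sqrt\tau$ and vanish outside the rows in $S$.

Hence the entries of $\Omega-I$ are $\lesssim(nk)^{-1/2}$ on $S\times S$. Elsewhere they are $\lesssim\sqrt{\tau/n}+1/n\le C\sqrt\kappa\,\eta_0$. The entries of $\theta_h$ are $\lesssim n^{-1/2}$, and $t\le k/n$. So $\mathrm P(\eta_0)$ holds with prior probability $1-o(1)$.

**One round.** Suppose $\mathrm P(\eta)$ holds with $\eta\le\eta_0$, and put $b=C\eta/\varrho$ with $C$ large. By Lemma 4, for each $|x|\le\eta$ there is a probability law
$$\nu_x=(1-\varrho)\delta_{-x}+\varrho(1+\psi_x)\operatorname{Unif}[-b,b],\qquad\psi_0=0,$$
whose first 30 moments equal those of $\nu_0$. In particular, it has mean zero and variance at most $\varrho b^2$.

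Let $E$ be symmetric with zero diagonal and independent entries $E_{ll'}\sim\nu_{R_{ll'}}$ for $l<l'$. Define
$$\Theta'=(I+\tfrac12E)\Theta(I+\tfrac12E)=I+G+(R+E)+R',\qquad R'=\tfrac12(EA+AE)+\tfrac14E\Theta E .$$

The following bounds hold with probability $1-O(n^{-10})$. Each row of $R+E$ has $O(\varrho n)$ non-zero entries. Since $k\ge n^{2/3}$, we have $b\le n^{-7/12}$ and $b\sqrt{\varrho n}\le n^{-1/4}$. The matrix Bernstein inequality then gives $\|E\|\lesssim n^{-1/4}$. The scalar Bernstein inequality gives
$$(EA)_{ll'}\lesssim b\sqrt\varrho\sqrt{k/n}+bk/n\le C\kappa\eta .$$
For $l\ne l'$, condition on the column $E_{l'}$. The vector $\Theta E_{l'}$ has norm $\lesssim n^{-1/4}$ and entries $\lesssim b$. Bounding the term containing $E_{ll'}$ directly, and the others by Bernstein's inequality,
$$(E\Theta E)_{ll'}\lesssim b\sqrt\varrho\,n^{-1/4}+b^2\le C\kappa\eta .$$
The diagonal entries of $R'$ are $\lesssim n^{-1/2}$.

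Absorb $R+E$ and the diagonal of $R'$ into $G$. Then $\Theta'$ has property $\mathrm P(\sqrt\kappa\,\eta)$. Its spectrum has moved by $o(1)$, and its $(1,1)$ entry by $\lesssim n^{-1/2}$.

**The mixtures stay close.** Fix $\Theta$, and view the density of the sample under $\Theta'$ as a function of one entry $E_{ll'}$. While $\|E\|\le1$, its $r$-th derivative has $L^1$ norm $O(n^{r/2})$. Indeed, varying one entry is a perturbation of bounded rank. For one observation, each derivative of the density divided by the density is therefore centred with bounded variance. By Leibniz's rule, the corresponding ratio for $n$ observations is a finite combination of degenerate $U$-statistic sums of order at most $r$. Each has $L^2$ norm $O(n^{r/2})$.

Replace the entries of $E$, one at a time, by independent draws from $\nu_0$. The bound on $\|E\|$ holds at every intermediate stage. By Taylor's theorem and moment matching, the law of the sample changes in total variation by
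$$O\big(n^2\{(b\sqrt n)^{31}+n^{-10}\}\big)=o(1).$$
The resulting matrix $E^0$ is independent of $\Theta$. The new sample is then distributed as $\mathbf X(I+\frac12E^0)^{-1}$, where $\mathbf X$ is a sample under $\Theta$. This is the same randomization under both hypotheses. So one round increases the distance between the mixtures by at most $o(1)$. Conditioning the priors on the events used above costs a further $o(1)$.

**Conclusion.** After $\lceil6/\zeta\rceil$ rounds, $\eta\le n^{-3}$. Delete $R$. By Pinsker's inequality, this changes the law of the sample by $O(\sqrt n\|R\|_F)=o(1)$. Every column now has $O(\varrho n)=O(\kappa^{-2}k)$ non-zero entries. Condition A1 still holds, because it held initially with a fixed margin. ∎
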